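# Blow-up and the critical diffusion exponent for a repulsive Keller–Segel system of porous medium type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the fully parabolic repulsive Keller–Segel system with porous medium diffusion of exponent $m$ in dimension $d$. For every $m\in(1,3/2)$ we construct solutions that blow up in finite time, in any ball, once $d(3/2-m)$ is large. The singularity is the self-similar collapse of a hole in the support. A companion estimate gives global solutions when $d(3/2-m)<1$. Hence the critical exponent is $3/2-\Theta(1/d)$ as $d\to\infty$.

## 1. Introduction

The subject of this paper is the system
$$\rho_t=\Delta\rho^m+\nabla\cdot(\rho\nabla c),\qquad c_t=\Delta c+\rho\qquad\text{in }\Omega\times(0,T),\tag{1.1}$$
with $m>1$, $d\ge3$ and no-flux boundary conditions. The first equation is a porous medium equation with drift $-\nabla c$, so cells move away from their own signal. The entropy $\int(\rho\log\rho+\frac12|\nabla c|^2)$ decreases, and repulsion is commonly expected to prevent blow-up [3]. For $m=1$ this is a theorem in the plane [5]; see [4] for a conditional result in three dimensions.

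For $m>1$, Freitag [9] obtained bounded solutions when $m>1+(d-1)(d-2)/d^2$. Hwang, Kang and Kim [11] developed an $L^q$ theory for drifts in scaling classes and lowered the threshold to $\max\{2-\frac3d,\frac{2d}{d+2}\}$. They left open whether (1.1) can blow up at all. We show that it can, and we locate the threshold.

The relevant scaling appears when $\Delta c$ is dropped. For $m<3/2$ put
$$a=\frac1{3/2-m},\qquad b=(m-1)a,\qquad \beta=\frac1{2+b},\qquad\text{so that } a=2+2b.$$
The reduced system
$$\rho_t=\Delta\rho^m+\nabla\cdot(\rho\nabla c),\qquad c_t=\rho\tag{1.2}$$
is invariant under
$$(\rho,c)\mapsto(\lambda^a\rho,\lambda^bc)(\lambda x,\lambda^{1/\beta}t).\tag{1.3}$$
In (1.1), this change multiplies $\Delta c$ by $\lambda^b$, so signal diffusion is negligible at small scales. The mass is multiplied by $\lambda^{a-d}$. The governing parameter is therefore $d/a=d(3/2-m)$.

| Range | Behaviour | Reference |
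|---|---|---|
| $d(3/2-m)\ge K$ | finite-time blow-up | Theorem 2.2 |
| $d(3/2-m)<1$ | global bounded solutions | Theorem 2.3 |

The blow-up solution has a hole. Cells on its rim deposit signal behind them, and the signal pushes them inward ever faster. The profile is a relative of the Aronson–Graveleau focusing solution [2] and of Guderley's converging shock [10], but its density becomes infinite.

Several ideas come from elsewhere. Treating a dissipative term as a perturbation of a self-similar solution follows Merle, Raphaël, Rodnianski and Szeftel [13]. The linearized problem is inverted by Taubes' method for periodic ends [16]. Backward caloric weights go back to Struwe [15]. The exponent $3/2-1/d$ occurs in [18] for generalized solutions of a related consumption model.

Section 2 states the results and Section 3 collects tools. Section 4 proves the a priori estimates. Sections 5 and 6, which do not depend on Section 4, construct the profile and the blow-up solution. Section 7 proves its uniqueness.

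## 2. Main results

Throughout, $\Omega$ is $\mathbb R^d$ or a smooth bounded convex domain. We write
$$\kappa=m-1,\qquad p=\tfrac m\kappa\rho^\kappa,\qquad z=p+c,\qquad F(p)=(\kappa p_+/m)^{1/\kappa}.$$
Then $\rho=F(p)$ and $\rho_t=\nabla\cdot(\rho\nabla z)$. With the Neumann heat semigroup, let $\mathcal T\mu(t)=\int_0^te^{(t-s)\Delta}\mu(s)\,ds$. The data satisfy
$$0\le\rho_0\in L^1\cap L^\infty,\qquad 0\le c_0\in L^1\cap W^{2,\infty},\qquad \partial_\nu c_0=0.\tag{2.1}$$

**Definition 2.1.** A pair $(\rho,c)$ with $\rho\ge 0$ is a *bounded weak solution* on $[0,T)$ if the following hold.

(i) $\rho\in L^\infty(0,T';L^1\cap L^\infty)$ and $\nabla\rho^m\in L^2(\Omega\times(0,T'))$ for all $T'<T$.

(ii) $c=e^{t\Delta}c_0+\mathcal T\rho$.

(iii) For all $\varphi\in C_c^\infty(\bar\Omega\times[0,T))$,
$$\iint\big\{\rho\varphi_t-(\nabla\rho^m+\rho\nabla c)\cdot\nabla\varphi\big\}=-\int\rho_0\varphi(\cdot,0).$$

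Our main result is the following.

**Theorem 2.2.** For every $m_0\in(1,3/2)$ there is $K=K(m_0)$ with the following property. Let
$$m_0\le m\le\frac32-\frac Kd,$$
and let $\Omega$ be any ball centred at the origin. Then there are radial data (2.1), with $\rho_0$ Lipschitz and $c_0$ smooth, a time $T<\infty$, and a bounded weak solution on $[0,T)$ such that:

(i) $\rho(\cdot,t)$ vanishes exactly on a closed ball of radius $R(t)\approx(T-t)^\beta$.

(ii) With $\ell=|x|+(T-t)^\beta$, we have $\rho\le C\ell^{-a}$ and $|\nabla c|\le C\ell^{-1-b}$. Moreover $\rho\ge C^{-1}|x|^{-a}$ for $|x|\ge2R(t)$. In particular
$$\|\rho(t)\|_\infty\approx(T-t)^{-1/(2-m)}.$$

(iii) Every bounded weak solution with these data coincides with this one on their common interval. Hence none continues past $T$.

The next theorem shows that this range is optimal up to the value of $K$.

**Theorem 2.3.** If $m>3/2-1/d$, then (1.1) has a bounded weak solution on $[0,\infty)$ for all data (2.1).

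**Corollary 2.4.** Let $m_*(d)$ be the infimum of those $m_1>1$ such that, for every $m>m_1$, all data (2.1) in the unit ball yield a global bounded weak solution. There is an absolute constant $K$ such that, for large $d$,
$$\frac32-\frac Kd\le m_*(d)\le\frac32-\frac1d .$$
A fixed $m>1$ yields global solutions for all data in all dimensions $d\ge 3$ if and only if $m\ge3/2$.

**Remark 2.5.** (i) Put $q=d/a$. Theorem 2.2(ii) gives $\|\rho(t)\|_q^q\approx|\log(T-t)|$ as $t\to T$. It also gives $\|\nabla c(t)\|_{q_1}\le C(T-t)^{-1/q_2}$ whenever $\frac d{q_1}+\frac{2+b}{q_2}=1+b$ and $q_2<\infty$. So the drift misses the scaling invariant class $\mathcal S_{m,q}^{(q_1,q_2)}$ of [11] by at most a logarithm.

(ii) We do not compute $K$. The case $d=3$, $1<m\le7/6$ is not settled here.

## 3. Preliminaries

### 3.1. The heat semigroup

We use the Sobolev inequality, maximal $L^s$ regularity and the standard $L^p$–$L^q$ semigroup estimates. Their constants are uniform over balls of radius at least one. Convexity also gives
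$$|\nabla e^{t\Delta}f|\le e^{t\Delta}|\nabla f|,\qquad e^{t\Delta}f\le(t'/t)^{d/2}e^{t'\Delta}f\quad(f\ge0,\ t\le t').\tag{3.1}$$
The second inequality is due to Li and Yau [12]. For $\psi>0$ with $\partial_\nu\psi=0$, [17, Lemma 3.3] implies
$$\int|\Delta\psi|^2/\psi\le C_d\int\psi|D^2\log\psi|^2.\tag{3.2}$$

**Lemma 3.1.** Let $\Omega$ be bounded and let $\phi,\phi_T\ge0$ be smooth. Let $\psi$ solve $-\psi_t-\Delta\psi=\phi^2$ with $\partial_\nu\psi=0$ and $\psi(T)=\phi_T^2$. Put
$$N=\iint\phi^2+\int\phi_T^2,\qquad\mathcal F=\iint|\nabla\phi|^2+\int|\nabla\phi_T|^2 .$$
Then, for $\mu\ge0$,
$$\iint\mu\psi\le\|\mathcal T\mu\|_\infty N,\qquad\iint\mu\frac{|\nabla\psi|^2}\psi\le4\|\mathcal T\mu\|_\infty\mathcal F,\qquad\iint\frac{|\Delta\psi|^2}\psi\le C\mathcal F.$$
If $\phi_T=0$ and $\phi\le1$, then $\psi\le\sigma+C\log(2+T/\sigma)\|\mathcal T\phi^2\|_\infty$ for every $\sigma>0$.

*Proof.* The first bound is duality. By (3.1) and Cauchy–Schwarz, $|\nabla\psi|^2/\psi$ is at most four times the solution with data $|\nabla\phi|^2$, $|\nabla\phi_T|^2$. This gives the second bound. The third follows from (3.2) and the Fisher information inequality
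$$-\frac d{dt}\int\frac{|\nabla\psi|^2}\psi+2\int\psi|D^2\log\psi|^2\le4\int|\nabla\phi|^2 .$$
For the last bound, extend $\phi$ by zero after $T$. By (3.1),
$$\int_\sigma^{2\sigma}e^{s\Delta}\phi^2(t+s)\,ds\le3^{d/2}\int_\sigma^{2\sigma}e^{(4\sigma-s)\Delta}\phi^2(t+s)\,ds\le3^{d/2}\|\mathcal T\phi^2\|_\infty .$$
Sum over dyadic intervals. ∎

### 3.2. Degenerate Schauder theory

Consider $\mathcal P=\partial_t-xA_1\partial_x^2-A_2\partial_x+A_3$ on $x\ge0$. Assume that the coefficients are Lipschitz, that $A_1>0$, and that $A_2>0$ at $x=0$. Let $|\cdot|_\alpha$ be the Hölder norm for the distance $|\sqrt x-\sqrt{x'}|+|t-t'|^{1/2}$, and put
$$|f|_{2+\alpha}=|f|_\alpha+|f_x|_\alpha+|f_t|_\alpha+|xf_{xx}|_\alpha .$$
We use the following facts from [6, 7, 8]. The initial value problem is solvable in this class with no condition at $x=0$. The maximum principle holds. On nested backward neighbourhoods,
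$$|f|_{2+\alpha}\le C(|\mathcal Pf|_\alpha+\sup|f|).$$

## 4. A priori estimates

In this section $\Omega$ is bounded and $(\rho,c)$ is a smooth solution on $[0,T]$ with $\rho>0$. Constants depend only on $m$, $d$, an upper bound for $T$, the norms in (2.1), and the constants of Section 3.1.

The hypothesis of Theorem 2.3 says that $\delta_0:=2-(1-2/d)/\kappa>0$. Fix $j\ge3$ with $s:=2+\kappa(j-1)>d+2$, and put
$$\delta=\min\{1,\delta_0\},\quad\epsilon=\frac\delta{8j},\quad\gamma=j-1+\frac1\kappa,\quad r_k=k^{-1/(d\kappa)},\quad A=1+\iint\rho z^\gamma .$$
Note that $k^{1/\kappa}r_k^2=k^{2-\delta_0}$ and $\rho\le Cz^{1/\kappa}$. Our aim is to prove $A\le C$.

**Lemma 4.1.**

(i) $\int|\nabla c(t)|^2\le C$, and $|\{z(t)>k\}|\le Cr_k^d$ for $k\ge1$.

(ii) $\iint\rho^s+\iint\rho z^{j-1}|\nabla z|^2\le CA$.

(iii) $\mathcal T(\rho h(z))\le\int_0^\infty h$ for every nonincreasing $h\ge0$.

*Proof.* (i) We have
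$$\frac d{dt}\int\Big[(1+\rho)\log(1+\rho)-\rho+\tfrac12|\nabla c|^2\Big]\le-\int|\Delta c|^2-\int\log(1+\rho)\Delta c\le\tfrac14\int\rho .$$
Mass is conserved, so $c$ is bounded in $L^{2d/(d-2)}$ and $p^{1/\kappa}$ is bounded in $L^1$. Since $2d/(d-2)>1/\kappa$, the claim follows.

(ii) Let $H=\int_0^\rho(p(\sigma)+c)^jd\sigma$. Then
$$\frac d{dt}\int H+j\int\rho z^{j-1}|\nabla z|^2=\int H_c\,c_t\le j\int\rho z^{j-1}|c_t| .$$
By maximal regularity, $c_t$ is a bounded function plus a function of $L^s$ norm at most $C\|\rho\|_s$. Both $\rho^s$ and $(\rho z^{j-1})^{s'}$ are at most $C\rho z^\gamma$. Apply Hölder's inequality.

(iii) Since $z\ge c$, we have $(\partial_t-\Delta)\int_0^ch\ge\rho h(c)\ge\rho h(z)$. ∎

Fix $\theta>0$ and let $k$ be large. By (i) and the Sobolev inequality,
$$\int f^2\le Cr_k^2\int|\nabla f|^2\quad\text{if $f$ vanishes outside }\{z(t)>\theta k\}.\tag{4.1}$$

**Lemma 4.2.** In Lemma 3.1 let $\phi,\phi_T\le1$. Suppose that $\phi$ vanishes outside $\{z>\theta k\}$ and that $\phi_T$ vanishes outside $\{c(T)>\theta k\}$. With $\Psi=\sup\psi$,
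$$\mathcal V:=\iint\phi^2|\nabla c|^2+\int\phi_T^2|\nabla c(T)|^2\le Ck^{2-2\epsilon}\mathcal F+C\big(\Psi k^{3\delta/8-j}+k^{\epsilon-\gamma}\big)A .$$

*Proof.* Put $L=k^{1-2\epsilon}$ and $\tilde\rho=1+\rho z^\epsilon$. Differentiate $\int\psi(\rho\log\rho-\rho+\frac12|\nabla c|^2)$, using Bochner's formula and $\partial_\nu|\nabla c|^2\le0$. The terms $\psi\nabla\rho\cdot\nabla c$ cancel, and we obtain
$$\tfrac12\mathcal V+\iint\psi|D^2c|^2\le CN+C\iint\tilde\rho|\psi_t|+\iint\rho|\log\rho||\nabla\psi||\nabla z| .\tag{4.2}$$

In the last integral, apply Young's inequality with the weight $L^{-1}\max(1,z/L)^{j-1}$. Use $\rho\log^2\rho\le C(1+\rho z^{2\epsilon})$, Lemma 3.1, and Lemma 4.1 with $h=\max(L,z)^{2\epsilon}\min(1,L/z)^{j-1}$. The integral is then at most
$$L^{-1}\mathcal D+C\Psi L^{-j}A+CL^{2+2\epsilon}\mathcal F,\qquad\mathcal D:=\iint_{z<L}\psi\rho|\nabla z|^2 .$$

To bound $\mathcal D$, let $G=\int_0^\rho(L-p(\sigma)-c)_+d\sigma$. Then $0\le G\le L\rho$ and $|G_c|\le\rho$. Also $\psi G=0$ at time $T$, because $\theta k\ge L$. Differentiating $\int\psi G$ and using Young's inequality gives
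$$L^{-1}\mathcal D\le2\iint\rho|\psi_t|+\frac2L\iint\psi\rho|c_t|+CL^2\mathcal F .$$

Now insert $|\psi_t|\le\phi^2+|\Delta\psi|$ and $|c_t|\le\rho+|\Delta c|$. Use Young's inequality and Lemma 3.1, and absorb $\iint\psi|\Delta c|^2$ into (4.2). This yields
$$\mathcal V\le C\Big(N+L^{2+2\epsilon}\mathcal F+\Psi L^{-j}A+\iint\tilde\rho\phi^2+\frac1L\iint\psi\tilde\rho^2\Big).$$
We have $\iint\tilde\rho\phi^2\le N+Ck^{\epsilon-\gamma}A$. Splitting at $z=L$ gives
$$L^{-1}\iint\psi\tilde\rho^2\le CL^{1/\kappa+2\epsilon}N+C\Psi L^{2\epsilon-j}A .$$
Finally, $N\le Cr_k^2\mathcal F$ by (4.1), and $L^{1/\kappa+2\epsilon}r_k^2\le k^{2-2\epsilon}$. ∎

**Proposition 4.3.** $A\le C$.

*Proof.* Let $\vartheta$ be a smooth cutoff, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$.

*Large signal.* Put $\mathcal V(k)=\iint_{c>k}|\nabla c|^2+r_k^2\int_{c(T)>k}|\nabla c(T)|^2$. Take $\phi=\vartheta(c/k)$ and $\phi_T=r_k\phi(T)$. Then $\mathcal F\le Ck^{-2}\mathcal V(k/2)$, and
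$$\Psi\le r_k^2+\int_0^T\min\{1,Cr_k^d(1+t^{-d/2})\}\,dt\le Cr_k^2 .$$
Lemma 4.2 gives
$$\mathcal V(k)\le Ck^{-2\epsilon}\mathcal V(k/2)+Ck^{1-\gamma-\delta/2}A .$$
Since $\mathcal V\le C$, a fixed number of iterations gives $\mathcal V(k)\le Ck^{1-\gamma-\delta/2}A$. Testing the equation for $c$ with $(c-k/4)_+$ and using (4.1), we get
$$\iint_{c>k/2}\rho\le Ck^{-1}\mathcal V(k/4)\le Ck^{-\gamma-\delta/2}A .\tag{4.3}$$

*Large pressure.* Let $E_i=\{p>2^{-i}k,\ z<2^{i+1}k\}$ and $\mathcal V_i=\iint_{E_i}|\nabla c|^2$. Take
$$\phi=\vartheta(2^ip/k)\big(1-\vartheta(z/2^{i+2}k)\big),\qquad\phi_T=0 .$$
Then $\phi=1$ on $E_i$ and $\phi=0$ outside $E_{i+1}$. On $E_{i+1}$ we have $\rho\approx k^{1/\kappa}$. So Lemma 4.1(ii) and $\nabla p=\nabla z-\nabla c$ give
$$\mathcal F\le Ck^{-2}(\mathcal V_{i+1}+k^{-\gamma}A).$$
Lemma 4.1(iii) gives $\mathcal T\phi^2\le Ck^{1-1/\kappa}$, so $\Psi\le Ck^{1-1/\kappa}\log k$ by Lemma 3.1. Hence
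$$\mathcal V_i\le Ck^{-2\epsilon}\mathcal V_{i+1}+Ck^{\delta/2-\gamma}A .$$
Iterating as before, $\mathcal V_2\le Ck^{\delta/2-\gamma}A$. By (4.1),
$$\iint_{E_1}\rho\le Ck^{1/\kappa}r_k^2k^{-2}(\mathcal V_2+k^{-\gamma}A)\le Ck^{-\gamma-\delta/2}A .\tag{4.4}$$

The set $\{k<z\le2k\}$ lies in $\{c>k/2\}\cup E_1$. Summing (4.3) and (4.4) over dyadic $k\ge k_1$ gives $A\le Ck_1^\gamma+Ck_1^{-\delta/2}A$. Choose $k_1$ large. ∎

**Proof of Theorem 2.3.** For smooth positive data in a bounded domain, a local classical solution exists [1]. Proposition 4.3 bounds $\rho$ in $L^s$ with $s>d+2$, hence $\nabla c$ in $L^\infty$. Moser iteration then bounds $\rho$ in $L^\infty$. The density is Hölder continuous by [14], so $\Delta c$ is bounded and $\rho$ stays positive. The solution is therefore global.

For general data, approximate by smooth positive data, using the balls $B_n$ if $\Omega=\mathbb R^d$. All $L^\infty$ bounds are uniform, and testing with $\rho^m$ bounds $\nabla\rho^m$ in $L^2$. The Aubin–Lions lemma allows passage to the limit. ∎

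## 5. Existence of a self-similar solution

From now on $\kappa_0:=m_0-1\le\kappa<1/2$ and $r=|x|$, and the singular time is $t=0$. We seek a solution of (1.2) for $t<0$ of the form
$$\rho_*=|t|^{-a\beta}U(y),\qquad(p_*,c_*,z_*)=|t|^{-b\beta}(P,V,Z)(y),\qquad y=r|t|^{-\beta}.$$
The profile equations are
$$\beta(aU+yU_y)=y^{1-d}(y^{d-1}UZ_y)_y,\qquad\beta(bV+yV_y)=U .\tag{5.1}$$

**Proposition 5.1.** There is $\eta_0(\kappa_0)>0$ such that, if $\eta:=a/d\le\eta_0$, then (5.1) has a solution on some $[y_0,\infty)$ with the following properties.

(i) $P>0$ on $(y_0,\infty)$, $P(y_0)=V(y_0)=0$, and $P_y(y_0)=Z_y(y_0)=\beta y_0$.

(ii) $Z\in C^4[y_0,\infty)$, and $V$ extended by zero is $C^3$.

(iii) $p_*$ and $c_*$ extend smoothly to $\{t=0,\ r>0\}$, and $p_*>0$ there.

*Proof.* **Step 1: reformulation.** Let primes denote derivatives in $\xi=d\log(y/y_0)$, and put
$$\lambda=\frac{Z_y}{\beta y},\quad q=\frac{V_y}{\beta y},\quad u=\frac U{(\beta y)^2},\quad w=\frac{d\kappa P}{\beta y^2},\quad J=\frac{U'}U,\quad D=\lambda-q=wJ,\quad v=u-q .$$
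Note that $2/d=\eta(1-2\kappa)$. Then (5.1), with zero flux at $y_0$, becomes
$$\lambda=1-(1-\eta)\int_0^\xi\frac{U(s)}{U(\xi)}e^{s-\xi}ds,\qquad v'=\eta\kappa u-\eta(1-\kappa)v,\qquad w'=\kappa D-\frac2dw,\tag{5.2}$$
with $w(0)=v(0)=0$. Here
$$U=\mathrm{const}\cdot(we^{2\xi/d})^{1/\kappa},\qquad u=\eta Y(w/m)^{1/\kappa}e^{2(1/\kappa-1)\xi/d}.$$
The number $Y>0$ is proportional to $y_0^{2/\kappa-2}$ and is our shooting parameter.

Near $\xi=0$, (5.2) is a contraction for the function $w/\xi$ in a neighbourhood of the constant $\kappa$. The solution depends continuously on $(\eta,Y,\kappa)$, including at $\eta=0$ and $\kappa=1/2$. It continues as long as $w$ stays in a compact subset of $(0,\infty)$.

Differentiating (5.2) gives
$$\lambda'=\eta+J(1-\lambda)-\lambda,\qquad q'=Ju-\eta(1-\kappa)q,\qquad u'=(J-2/d)u,\tag{5.3}$$
and therefore
$$D'=-\Gamma D+G,\qquad\Gamma=1-\frac{1-\lambda-u}w,\qquad G=\eta-\big(1-\eta(1-\kappa)\big)q .\tag{5.4}$$

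For (ii), suppose $P\in C^k$ up to $y_0$. Then $D$ and $(1-\lambda)/w$ are $C^{k-1}$, so (5.3) gives $Z\in C^{k+1}$. Since $F\in C^2$, also $V\in C^{\min(k,2)+1}$. Taking $k=1,2,3$ in turn proves (ii).

**Step 2: the boundary layer.** Let $\xi_\eta=\eta^{-1/2}$. We claim that, as $\eta\to0$, uniformly for bounded $Y$ and $\kappa\in[\kappa_0,1/2]$,
$$\Big(w,\ \frac u\eta,\ \frac v\eta,\ \frac D\eta\Big)(\xi_\eta)=\Big(m,\ Y,\ 0,\ \frac{m(1-Y)}\kappa\Big)+o(1).\tag{5.5}$$

For $\eta=0$ the solution is $w=m(1-e^{-\kappa\xi/m})$, $D=e^{-\kappa\xi/m}$. So for small $\delta>0$ there is $\xi_1$ such that $|w-m|+|D|\le C\delta$ at $\xi_1$, once $\eta$ is small. On $[\xi_1,\xi_\eta]$, as long as $|w-m|+|D|\le\sqrt\delta$, we have
$$v=O(\eta^{3/2}),\qquad\Gamma=\kappa/m+O(\sqrt\delta),\qquad G/\eta=1-Y+O(\sqrt\delta)+o(1).$$
Then (5.4) gives $|D|\le C\delta e^{-\kappa(\xi-\xi_1)/2m}+C\eta$, and (5.2) gives $|w-m|\le C\delta+C\eta^{1/2}$. So the assumed bound persists up to $\xi_\eta$. Solving (5.4) and letting $\delta\to0$ proves (5.5).

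**Step 3: shooting.** We choose $1<Y_0<Y_1$ below, depending only on $\kappa_0$, and then take $\eta$ small. By (5.5), $D(\xi_\eta)<0$ for all $Y\in[Y_0,Y_1]$. As long as $D\le0$ after $\xi_\eta$, the functions $w$ and $u$ decrease, and
$$\lambda\le q\le u\le2\eta Y,\qquad0\le v\le2\eta Y .$$

Define two sets of parameters.

- $Y\in\mathcal A$ if $D<0$ on some interval $[\xi_\eta,\xi]$, with $w(\xi)<1/4$ and $J(\xi)<-1$.
- $Y\in\mathcal B$ if $D>0$ somewhere after $\xi_\eta$.

Both sets are open. They are disjoint: when $w<1/4$ and $J<-1$, (5.4) gives $D'\le J/2+C\eta<0$, so $D$, $w$ and $J$ keep decreasing. Write $\sigma=\eta(\xi-\xi_\eta)$.

*We have $Y_0\in\mathcal B$ if $Y_0$ is close to $1$.* Suppose that $D$ stays nonpositive. Then $G\ge-C\eta$. While $w\ge1+\kappa/2$ and $D$ is small, we have $\Gamma\ge\kappa/4$. Hence $|D|\le C\eta$ and $|dw/d\sigma|\le C$. So these bounds hold for $\sigma\le\sigma_0$, where $\sigma_0=\sigma_0(\kappa_0)\in(0,1)$.

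Take $Y_0=1+\sigma_0/16$. By (5.3) and (5.5), $q\le\eta(1+\sigma_0/8)e^{-\sigma/2}$. Therefore
$$D'\ge G\ge\eta(1-e^{-\sigma_0/8})\qquad\text{for }\sigma\in[\sigma_0/2,\sigma_0].$$
This $\xi$-interval has length $\sigma_0/2\eta$, which contradicts $|D|\le C\eta$.

*We have $Y_1\in\mathcal A$ if $Y_1$ is large.* Put $g_0=3^{-1/\kappa_0}$, so that $u\ge g_0\eta Y$ when $w\ge1/2$. We claim that $D<-g_0\eta Y/4$ after $\xi_\eta$. This holds initially by (5.5). While it holds, $dw/d\sigma\le-\kappa g_0Y/4$, so $\sigma\le C/Y$. Hence $v\le C\eta$ and $G\le C\eta-u/2$, with $C$ independent of $Y$. At a first point of equality,
$$D'\le\Gamma g_0\eta Y/4+C\eta-u/2 .$$
If $w\ge1/2$, use $\Gamma\le1$ and $u\ge g_0\eta Y$. If $w\le1/2$, use $\Gamma\le-1/2$. In both cases $D'<0$ for large $Y$, which proves the claim. Thus $w\to0$ and $J\to-\infty$ at a finite $\xi$.

By connectedness, some $Y\in[Y_0,Y_1]$ lies in neither set. Fix this $Y$.

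**Step 4: behaviour at infinity.** We have $D\le0$ after $\xi_\eta$. At a zero of $D$ we would have $D'=G=0$, hence $q>0$ and $q'<0$. Then $D''=G'>0$, which is impossible. So $D<0$.

Since $Y\notin\mathcal A$, we have $J\ge-1$ whenever $w<1/4$. Thus $w$ cannot vanish at finite $\xi$, and the solution is global. Because $J<0$, the functions $w,u,v$ are $O(e^{-2\xi/d})$, and then so is $\lambda=q+wJ$. By (5.3),
$$(\log y^aU)'=J+\eta=\lambda'+(1+J)\lambda .$$
So $y^aU$ has a positive limit. By (5.1), $y^bV$ converges and $|V_y|\le Cy^{-b-1}$. Since $J$ is bounded at infinity, $|P_y|\le Cy^{-b-1}$ as well.

It follows that, for $r>0$, $p_*$ and $c_*$ extend continuously to $t=0$, with locally bounded $r$-derivatives and $p_*>0$. They satisfy
$$z_t=\kappa(z-c)\Delta z+(z-c)_rz_r+F(z-c),\qquad c_t=F(z-c).\tag{5.6}$$
The first equation is uniformly parabolic there, so $z_{*r}$ is Hölder continuous. The second transfers the regularity of $z_*$ to $c_*$. A Schauder bootstrap proves (iii). ∎

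## 6. Existence of blow-up solutions

Fix the profile of Proposition 5.1; constants may now depend on it. Put
$$R_*(t)=y_0|t|^\beta,\qquad\nu=\min\{1,1/\kappa-2\}>0,\qquad\alpha=\nu/8 .$$
Note that $F''$ is locally $\nu$-Hölder continuous. We work with the unknowns $(z,c)$ because (5.6) contains no second derivative of $c$.

### 6.1. The linearized problem

Let $\mathcal C=\{t\le0,\ r\ge R_*(t),\ r>0\}$. Linearizing (5.6) gives, on $\mathcal C$,
$$\mathcal L(\zeta,\omega):=\zeta_t-\kappa p_*\Delta\zeta-(p_{*r}+z_{*r})\zeta_r+z_{*r}\omega_r-\big(\kappa\Delta z_*+F'(p_*)\big)(\zeta-\omega)=g,\tag{6.1}$$
$$\omega_t=F'(p_*)(\zeta-\omega),\qquad\omega=0\ \text{ for }r\le R_*(t).\tag{6.2}$$
On the free boundary, $\dot R_*=-z_{*r}$. So in the coordinate $x=r-R_*(t)$, the part of (6.1) acting on $\zeta$ has the form of Section 3.2, with $A_2=p_{*r}>0$ at $x=0$.

On the compact block $\mathcal C\cap\{1\le r\le4\}$ we use the norms of Section 3.2 near the free boundary, and the usual parabolic norms elsewhere. With $f^\lambda(r,t)=f(\lambda r,\lambda^{1/\beta}t)$, define
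$$\|\zeta\|_{X_s}=\sup_{\lambda>0}\lambda^{-s}|\zeta^\lambda|_{2+\alpha},\qquad\|g\|_{Y_s}=\sup_{\lambda>0}\lambda^{-s+1/\beta}|g^\lambda|_\alpha .$$

Equation (6.2) determines $\omega$ from the values of $\zeta$ at the same $r$. On the block,
$$\|\omega\|_{C^{1,1}}\le C|\zeta|_{2+\alpha}.\tag{6.3}$$
To see this, differentiate (6.2) twice in $r$. The term $F'(p_*)\zeta_{rr}$ is bounded. The only unbounded coefficient is $O(p_*^{1/\kappa-3})$, which is integrable in $t$ because $1/\kappa>2$. We may therefore regard $\mathcal L$ as an operator on $\zeta$ alone.

**Lemma 6.1.** For all real $s$ outside a discrete set $\Sigma$, every $g\in Y_s$ admits a solution of (6.1)–(6.2) with $\|\zeta\|_{X_s}\le C\|g\|_{Y_s}$.

*Proof.* Let
$$\mathcal L_\Lambda=\partial_t-\kappa p_*\Delta-(p_{*r}+z_{*r})\partial_r+\Lambda r^{-1/\beta}.$$
For $s$ in a bounded set and $\Lambda$ large, $\mathcal L_\Lambda r^s\ge r^{s-1/\beta}$. Exhaustion by bounded domains, this barrier and the local Schauder estimates show that $\mathcal L_\Lambda:X_s\to Y_s$ is onto. The barrier $r^{s+1}+r^{s-1}$ shows that it is injective. By (6.3), $\mathcal L-\mathcal L_\Lambda$ maps bounded sets to sets of Lipschitz functions on each block, so it is compact there.

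For $s\in\mathbb C$, consider $\mathcal L(s)=r^{-s+1/\beta}\mathcal Lr^s$ acting on functions with $f^2=f$, that is, functions invariant under dilation by $\lambda=2$. By the above, $\mathcal L(s)$ is a holomorphic family of Fredholm operators of index zero.

We claim that $\mathcal L(-N)$ is injective for large real $N$. Let $\zeta\in X_{-N}$ be real with $\mathcal L\zeta=0$, and put
$$E(t)=\int_{R_*}^\infty(\zeta^2+\omega^2+r^2\omega_r^2)\,dr .$$
Differentiating $E/2$ and integrating by parts produces the term $-\kappa\int p_*\zeta_r^2$ and the boundary term $-\frac12(1-\kappa)p_{*r}\zeta^2\le0$. The only other term containing $\zeta_r$ is $r^2F'(p_*)\zeta_r\omega_r$. It is absorbed, because $r^2F'(p_*)^2/p_*\le Cr^{-1/\beta}$. All remaining coefficients are $O(r^{-1/\beta})$, hence $O(1/|t|)$.

So $E'\le C_0E/|t|$, with $C_0$ independent of $N$. On the other hand, $E\le C|t|^{-(2N-1)\beta}$. Integrating from $t=-\infty$ gives $E=0$ when $(2N-1)\beta>C_0$. This proves the claim.

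By the analytic Fredholm theorem, $\mathcal L(s)^{-1}$ is meromorphic. Its poles are invariant under translation by $2\pi i/\log2$, so their real parts form a discrete set $\Sigma$.

Let $s\notin\Sigma$. Split $g=\sum_jg_j$, with $g_j$ supported where $r\approx2^j$. For $\varsigma\in\mathbb C$, the function
$$g_{j,\varsigma}=\sum_{k\in\mathbb Z}2^{k(1/\beta-\varsigma)}g_j(2^kr,2^{k/\beta}t)$$
equals $r^{\varsigma-1/\beta}$ times a dilation-invariant function. Solve $\mathcal L\zeta_{j,\varsigma}=g_{j,\varsigma}$, and average over one period of $\operatorname{Im}\varsigma$ on the line $\operatorname{Re}\varsigma=s$. The result $\zeta_j$ satisfies $\mathcal L\zeta_j=g_j$.

The integrand is periodic and holomorphic, so the line can be moved to $\operatorname{Re}\varsigma=s\pm\epsilon$ for small $\epsilon>0$. Hence the weighted norm of $\zeta_j$ on the block $r\approx2^i$ is at most $C2^{-\epsilon|i-j|}\|g\|_{Y_s}$. Sum over $j$. ∎

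Fix $\theta\in(0,b/4)$ with $\theta-b\notin\Sigma$.

### 6.2. Passage to a ball

By (1.3), problem (1.1) in $B_{R_0}$ is equivalent to the problem in $B_L$ with
$$c_t=\varepsilon\Delta c+\rho,\qquad\varepsilon=(R_0/L)^b .$$
We solve the latter for $-\tau\le t<0$, with $\tau$ small and $L$ large. All constants below are independent of $\tau$ and $L$.

Extend $V$ by zero to $y<y_0$. Extend $Z$ to $[y_0/2,y_0)$ as a negative function, keeping it $C^4$. Let $\chi(r)$ be a cutoff equal to $1$ for $r\le2$ and to $0$ for $r\ge3$.

The pair $(\chi z_*+1-\chi,\ \chi c_*)$ solves (5.6) in $\mathcal C$ up to smooth residuals supported in $r\ge2$. From each component subtract $t$ times the value of its residual at $t=0$. Call the result $(\bar z,\bar c)$, and put $\bar p=\bar z-\bar c$. Then:

- $(\bar z,\bar c)=(z_*,c_*)$ for $r\le2$, and both functions are independent of $r$ for $r\ge3$;
- $\bar p$ is bounded below by a positive constant for $r\ge 2$;
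- the residuals $E_1,E_2$ of $(\bar z,\bar c)$ in the two equations (5.6) vanish at $t=0$ for $r\geq 2$, so $E_1,E_2,\partial_rE_2$ are $O(\tau^{1/2})$ in $C^\alpha$ there.

We set $F(\bar p)=F'(\bar p)=0$ for $r\le R_*$. Let $\bar{\mathcal L}$ be (6.1) with bars in place of stars, and let $\mathcal D=\mathcal C\cap\{r\le L,\ t\ge-\tau\}$.

Put $\ell=(\hat r^{1/\beta}+|t|)^\beta$, where $\hat r$ is smooth and nondecreasing, equals $r$ for $r\le1$, and is constant for $r\ge2$. A *block of scale* $\lambda$ is the intersection of $\{\lambda\le\ell\le4\lambda\}$ with an $r$-interval of length one. **Estimates on a block are always stated after the rescaling (1.3).** This rescaling leaves the equations unchanged, except that $\varepsilon$ becomes $\varepsilon_\lambda=\varepsilon\lambda^b$.

**Lemma 6.2.** Let $\tau$ be small, and let $|g|_\alpha\le\lambda^\theta$ on all blocks of $\mathcal D$. Then $\bar{\mathcal L}(\zeta,\omega)=g$ and (6.2), with $\bar p$ in place of $p_*$, have a solution with $\zeta_r=\omega_r=0$ at $r=L$. On all blocks it satisfies
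$$|\zeta|_{2+\alpha}+\|\omega\|_{C^{1,1}}\le C\lambda^\theta .$$

*Proof.* Cut $g$ off to $r\le1$, leaving it unchanged for $r\le1/2$. Extend it to $t<-\tau$ independently of $t$. This preserves the Hölder bounds, because the free boundary is Lipschitz in time on each block. Apply Lemma 6.1 with $s=\theta-b$. Multiply $(\zeta,\omega)$ by a cutoff in $r$ that equals $1$ for $r\le1$ and $0$ for $r\ge2$. Such multiplication preserves (6.2).

The remaining error is bounded in $C^\alpha$ and supported in $r\ge1/2$. Solve for it on $1/8\le r\le L$, with zero initial values, a Dirichlet condition at $1/8$ and a Neumann condition at $L$. This problem is uniformly parabolic, and the terms in $\omega$ are a small perturbation for short time.

Multiply this second solution by a cutoff that equals $1$ for $r\ge1/2$ and $0$ for $r\le1/4$. The commutator involves only $\zeta,\zeta_r,\omega$. These are $O(\tau^{1/2})$ in $C^\alpha$, since the initial values vanish. A Neumann series removes the commutator. ∎

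### 6.3. The nonlinear problem

We choose $\Lambda$, $M$, $\delta$, $\tau$, $L$ in this order, with $\delta$ and $\tau$ small and the others large. Put $\delta_\lambda=\delta\lambda^\theta$ and $\sigma=b-(1+\nu/2)\theta>0$.

For $s>0$ let $W_s=\ell^{-s}\exp(\Lambda t\,\ell^{-1/\beta})$. Direct computation gives $e^{-\Lambda}\ell^{-s}\le W_s\le\ell^{-s}$ and
$$\partial_tW_s\ge\ell^{-1/\beta}\big(\beta s+C^{-1}\Lambda\mathbf 1_{r\ge R_*/2}\big)W_s,\qquad|\Delta W_s|\le C_\Lambda\ell^{-1/\beta}W_s .\tag{6.4}$$

Let $[\cdot]$ be the Lipschitz seminorm for the distance $|r-r'|+|t-t'|^{1/2}$. Let $\mathcal S$ be the set of radial triples $(\zeta,\omega,e)$, with $\zeta$ defined on $\mathcal D$ and $\omega,e$ on the whole ball, that have zero $r$-derivative at $r=L$ and satisfy the following.

- **(S1)** Equation (6.2) holds with $\bar p$, and $|\zeta|_{2+\alpha}+\|\omega\|_{C^{1,1}}\le\delta_\lambda$ on blocks.
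- **(S2)** Without rescaling, $|e|\le\delta^{1+\nu/2}W_\sigma$, $\ |e_r|\le\delta^{1+\nu/2}W_{\sigma+1}$, and $|\Delta e|\le MW_{b+2}$.
- **(S3)** On blocks, $|e_t|\le M\delta_\lambda^{1+\nu/2}$ and $[e_t]\le M$.

This set is nonempty and convex. It is compact for locally uniform convergence away from $(r,t)=(0,0)$. Since $(1+\nu/2)(1-\alpha)\ge1+\nu/4$, interpolation gives, in the usual parabolic Hölder norm on $r\ge R_*/2$,
$$\|e\|_{C^\alpha}+\|e_r\|_{C^\alpha}+\|e_t\|_{C^\alpha}\le C\delta_\lambda^{1+\nu/4}.\tag{6.5}$$

**Step 1: the density.** Given a triple in $\mathcal S$, put $c=\bar c+\omega+e$. Define $R(t)=R_*(t)+h(t)$ by
$$\bar p(R,t)+\zeta(R_*,t)-(\omega+e)(R,t)=0 .$$
Near the free boundary, $\bar p_r$ is bounded below on blocks. So the implicit function theorem and (6.5) give a unique small $h$, with $\|h\|_{C^{1+\alpha/2}}\le C\delta_\lambda$.

Let $\Theta(r,t)=r+h(t)\chi_0(r/R_*(t))$, where $\chi_0$ is a cutoff supported in $(\frac12,2)$ and equal to $1$ near $1$. For $r\ge R(t)$ put
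$$\zeta^\Theta=\zeta\circ\Theta^{-1},\qquad z=\bar z+\zeta^\Theta,\qquad p=z-c=\bar p+\pi,\qquad\pi=\zeta^\Theta-\omega-e .$$
The function $p\circ\Theta-\bar p$ vanishes at $r=R_*$. It and its $r$-derivative are $O(\delta_\lambda)$ in the norm $|\cdot|_\alpha$. Therefore
$$\big|\,(p\circ\Theta)/\bar p-1\,\big|_\alpha\le C\delta_\lambda .\tag{6.6}$$
In particular $p>0$ for $r>R(t)$. Put $\rho=F(p)$ there, and $\rho=0$ for $r\le R(t)$.

**Step 2: the new signal.** Let $\tilde c$ solve the Neumann problem
$$\tilde c_t=\varepsilon\Delta\tilde c+\rho\,\mathbf 1_{t>-\tau},\qquad\tilde c(-2\tau)=(\bar c+\omega)(-\tau).$$
For $t\ge-\tau$ put $\tilde e=\tilde c-\bar c-\omega$. We show that $\tilde e$ satisfies (S2) and (S3).

We have $\Delta\rho=F'(p)(\Delta z-\Delta c)+F''(p)p_r^2$. On blocks, $p\Delta z$ is bounded and $F'(p)\le Cp$. So, without rescaling,
$$|\Delta\rho|\le C\ell^{-1/\beta}\big(\ell^{-b-2}+MW_{b+2}\big)\mathbf 1_{r\ge R_*/2}.$$
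Here $C$ is independent of $\Lambda$ and $M$ once $\delta$ is small.

At time $-\tau$, we have $\tau|\Delta\ell^{-b-2}|\le C\ell^{-b-2}$. Hence $|\Delta\tilde c|\le C\ell(\cdot,-\tau)^{-b-2}$ for $t\le-\tau$. By (6.4), if $\Lambda$ and then $M$ are large and $\varepsilon$ is small, $\frac M2W_{b+2}$ is a barrier for $\pm\Delta\tilde c$ on $t\ge-\tau$. This gives $|\Delta\tilde e|\le MW_{b+2}$.

On each block, $\Delta\tilde c$ is a bounded solution of a heat equation with diffusivity $\varepsilon_\lambda$ and bounded source. It exists for a further time at least $\tau/C$ before the block. Interior and Neumann gradient estimates, on cylinders of duration comparable to $\tau$, give
$$\varepsilon_\lambda\big(|\Delta\tilde c|+[\Delta\tilde c]\big)\le CM(\varepsilon_\lambda/\tau)^{1/2}\le\delta_\lambda^2 .\tag{6.7}$$
The last inequality holds for large $L$ because $4\theta<b$. At $t=-\tau$ we have $\tilde e=O(\varepsilon_\lambda)$, and $\tilde e_r=O(\varepsilon_\lambda^{1/2})$ by interpolation. So both are at most $\delta_\lambda^2$.

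For $t>-\tau$,
$$\tilde e_t=-F'(\bar p)e+Q+\varepsilon\Delta\tilde c-E_2,\qquad Q:=\rho-F(\bar p)-F'(\bar p)(\zeta-\omega-e).\tag{6.8}$$
We claim that $|Q|+|Q_r|\le C\delta_\lambda^{1+\nu}$ on blocks.

Consider first a strip $|r-R_*|\le C_1\delta_\lambda$, with $C_1$ large enough that it contains $R(t)$. There $p$ and $\bar p$ are $O(\delta_\lambda)$, and each term of $Q$ satisfies the bound separately. To the left of the strip, $Q=0$. To the right,
$$Q=\big[F(\bar p+\pi)-F(\bar p)-F'(\bar p)\pi\big]+F'(\bar p)(\zeta^\Theta-\zeta).$$
The bracket satisfies the bound by Taylor's formula, since $F''\in C^\nu$. For the last term, use
$$|\zeta^\Theta-\zeta|\le C\delta_\lambda^2,\qquad|\zeta^\Theta_r-\zeta_r|\le C\delta_\lambda^2/\bar p,\qquad F'(\bar p)\le C\bar p .$$
This proves the claim.

Choose $\tau$ so small that the residuals on $r\ge2$ are $O(\delta^2)$. Then (6.7), (6.8) and (S2) give, without rescaling,
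$$|\tilde e_t|\le\ell^{-1/\beta}\big(C\delta^{1+\nu/2}W_\sigma\mathbf 1_{r\ge R_*}+C_{\Lambda,M}\,\delta^{1+\nu}\ell^{-\sigma}\big)\le\delta^{1+\nu/2}\partial_tW_\sigma .$$
The last step uses (6.4), with $\Lambda$ large and then $\delta$ small. The same estimate holds for $\tilde e_{rt}$, with $\sigma+1$ in place of $\sigma$. Integration in time gives (S2).

The size bound in (S3) also follows from (6.8). Every term of (6.8) has seminorm $[\cdot]$ bounded independently of $M$, which gives the rest of (S3).

**Step 3: the remainder in the equation for $z$.** Put
$$\mathcal N=z_t-\kappa p\Delta z-p_rz_r-F(p)-\varepsilon\Delta\tilde c,\qquad g=\bar{\mathcal L}(\zeta,\omega)-\mathcal N\circ\Theta .$$
We claim that
$$|g|_\alpha\le C\delta_\lambda^{1+\nu/4}\quad\text{on all blocks}.\tag{6.9}$$
An exact expansion gives
$$\begin{aligned}\mathcal N={}&\Big\{\zeta^\Theta_t-\kappa p\Delta\zeta^\Theta-(\bar p_r+\bar z_r)\zeta^\Theta_r+\bar z_r(\omega+e)_r-\big(\kappa\Delta\bar z+F'(\bar p)\big)\pi\Big\}\\&+E_1-\pi_r\zeta^\Theta_r-\big[F(p)-F(\bar p)-F'(\bar p)\pi\big]-\varepsilon\Delta\tilde c .\end{aligned}$$

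After composition with $\Theta$, the braces differ from $\bar{\mathcal L}(\zeta,\omega)$ by four kinds of terms. We estimate each in $|\cdot|_\alpha$.

- The second-order term is $\kappa\big((p\circ\Theta)\Theta_r^{-2}/\bar p-1\big)\bar p\,\zeta_{rr}$. It is $O(\delta_\lambda^2)$ by (6.6).
- The other terms from the chain rule are $O(\delta_\lambda^2)$.
- Composition with $\Theta$ changes a Lipschitz function by $O(\delta_\lambda^{1-\alpha})$ times its Lipschitz norm. Applied to the coefficients and to $\omega,\omega_r$, this contributes $O(\delta_\lambda^{2-\alpha})$.
- The terms containing $e$ are bounded by (6.5).

In the second line of the expansion, the product is $O(\delta_\lambda^2)$ and the Taylor remainder is $O(\delta_\lambda^{2-\alpha})$. The term $\varepsilon\Delta\tilde c$ is bounded by (6.7).

Finally, $E_1$ is $O(\delta^2)$ on $r\ge2$. Near the free boundary it is $C^2$, by Proposition 5.1(ii), and it vanishes for $r\ge R_*$. So it contributes $O(\delta_\lambda^{2-\alpha})$ there. This proves (6.9).

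**Step 4: the fixed point.** To $(\zeta,\omega,e)\in\mathcal S$ assign all triples $(\tilde\zeta,\tilde\omega,\tilde e)\in\mathcal S$ such that $\tilde e$ is the function of Step 2 and $\bar{\mathcal L}(\tilde\zeta,\tilde\omega)=g$. This set is convex. For small $\delta$ it is nonempty, by Step 2, (6.9) and Lemma 6.2.

The correspondence has closed graph. Indeed, by the uniform Hölder bounds, convergence in $\mathcal S$ implies locally uniform convergence of $h$, $\rho$, $\tilde c$, $\Delta\tilde c$ and $g$. The Kakutani–Fan–Glicksberg theorem now gives a fixed point.

**Proof of Theorem 2.2 (i), (ii).** Take $K=1/\eta_0$, so that Proposition 5.1 applies. At the fixed point, $\tilde c=c$ and $\mathcal N=0$. Thus $c_t=\varepsilon\Delta c+\rho$ in $B_L$, and
$$p_t=\kappa p\Delta z+p_rz_r\qquad\text{for }r>R(t).$$
The latter equation is $\rho_t=\nabla\cdot(\rho\nabla z)$. Both $\rho$ and the flux $\rho\nabla z$ vanish at $r=R(t)$, and the Neumann conditions hold. So $(\rho,c)$ is a weak solution.

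At $t=-\tau$, $\rho$ is Lipschitz and $c$ is smooth. Adding a constant makes $c$ nonnegative. Undo the rescaling and shift time. Assertion (i) follows from the bound on $h$. Assertion (ii) follows from (6.6), (S1), (S2) and Proposition 5.1, together with $a\beta=1/(2-m)$. ∎

## 7. Proof of uniqueness

**Proof of Theorem 2.2 (iii).** Let $(\rho,c)$ be the solution just constructed, and fix $T'<T$. The function $c$ is radial with bounded Laplacian, so $D^2c$ is bounded on $[0,T']$.

Let $(\hat\rho,\hat c)$ be another bounded weak solution on $[0,T']$ with the same data. Let $\varphi$ solve $-\Delta\varphi=\rho-\hat\rho$ with $\partial_\nu\varphi=0$. Testing the difference of the equations with $\varphi$, and using the monotonicity of $\rho\mapsto\rho^m$, gives
$$\frac12\frac d{dt}\int|\nabla\varphi|^2\le\int\Delta\varphi\,\nabla c\cdot\nabla\varphi-\int\hat\rho\,\nabla(c-\hat c)\cdot\nabla\varphi .$$
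The first term on the right equals $\int\big(\frac12\Delta c\,|\nabla\varphi|^2-D^2c(\nabla\varphi,\nabla\varphi)\big)$, so it is at most $C\int|\nabla\varphi|^2$. The equation for $c-\hat c$ gives
$$\frac d{dt}\int(c-\hat c)^2+\int|\nabla(c-\hat c)|^2\le\int|\nabla\varphi|^2 .$$
Add the two inequalities and apply Young's and Grönwall's inequalities. We conclude that $\hat\rho=\rho$ and $\hat c=c$. ∎

Corollary 2.4 follows from Theorems 2.2 and 2.3, taking $m_0=5/4$ for its first assertion and $m_0=m$ for its second.
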